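\documentclass[10pt]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{introdefn}{Definition}
\newtheorem{intrormk}{Remark}[introthm]

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mcl}{\mathcal L}
\newcommand{\bard}{\overline{\mathcal D}}
\newcommand{\one}{\mathbf 1}
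\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}

\title{Geometry of Random Cayley Graphs of Arbitrary Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-6ex}

\begin{abstract}
Let $G$ be any finite group and let $G_k$ be its Cayley graph on $k$ independent uniform generators. Write $\nu(G)$ for the number of uniform elements needed to generate $G$ with probability $\frac12$. This number is bounded for simple groups and is $O(d(G)+\log\log|G|)$ for every group, where $d(G)$ is the rank. We assume only that $k\gg\nu(G)$.

We prove that the spectral gap, the Cheeger constant and the log-Sobolev constant of $G_k$ are deterministic to leading order. We also prove that the random walk has cutoff in $L_2$ and in $L_\infty$ at a deterministic time. In these metrics, the cutoff predicted by Aldous and Diaconis for $k\gg\log|G|$ therefore persists, for all groups, as long as $k$ is of larger order than the connectivity threshold.

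If moreover $\log k\ll\log|G|$, then all but $o(|G|)$ vertices lie at asymptotically the same distance from the identity, and this distance is deterministic up to a factor $2+o(1)$. Concentration of typical distance was shown for Abelian groups by Hermon and Olesker-Taylor.

The proofs use no structure theory of $G$. They rest on property (T) for $\Aut(F_k)$.
\end{abstract}

{\small
\begin{quote}
\emph{Keywords:} random Cayley graphs, typical distance, spectral gap, isoperimetry, cutoff, property (T)

\emph{MSC 2020 subject classifications:} 05C12, 05C48, 05C80; 20P05; 60B15, 60J27
\end{quote}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Statement of Results}

\subsection{Brief Overview of Results and Notation}

\subsubsection{Brief Overview of Results}

Hermon and Olesker-Taylor \cite{HOT:geom,HOT:cutoff} showed that a random Cayley graph of an Abelian group behaves very predictably once the number $k$ of generators diverges: under mild conditions, distances concentrate and the walk has cutoff. For an arbitrary group, theorems of this kind have required $k\gtrsim\log|G|$. Most groups of interest are generated by far fewer random elements.

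We treat every finite group, with $k$ only required to be large compared with the number of generators at which the graph becomes connected.

\begin{itemize}
\item \emph{Spectral Gap and Isoperimetry.} The spectral gap, the Cheeger constant and the log-Sobolev constant concentrate around deterministic values.
\item \emph{Cutoff.} The walk has cutoff in uniform distance, at a deterministic time.
\item \emph{Typical Distance.} The distance from the identity to a uniform vertex concentrates. Its dependence on the generators is at most a factor $2+o(1)$.
\item \emph{Few Generators.} Even for bounded $k$, all these statistics and the diameter are deterministic up to constant factors.
\end{itemize}

\subsubsection{Notation and Terminology}

Throughout, $G$ is a group of finite order $n\ge3$, and $Z=(Z_1,\dots,Z_k)$ is uniform on $G^k$. We write $G_k^-$ and $G_k^+$ for the undirected and directed Cayley graphs of $Z$; see \S\ref{sec:def}. Let $d(G)$ be the least size of a generating set, and let
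\[
\nu=\nu(G)\coloneqq\min\bigl\{r\ge1 : r\text{ independent uniform elements generate $G$ with probability}\ge\tfrac12\bigr\}.
\]
Thus $G_k$ is disconnected with probability more than $\frac12$ if $k<\nu$, and is connected with probability at least $1-2^{-\lfloor k/\nu\rfloor}$ in general. The following known bounds show what the hypothesis $k\gg\nu$ means in practice. We do not use them in the proofs.
\begin{itemize}
\item For simple groups, $\nu\lesssim1$ \cite{Dixon,KL,LS}. So $k$ may diverge arbitrarily slowly.
\item For soluble groups, $\nu\lesssim d(G)$ \cite{Mann,Lub}.
\item For all groups, $\nu\lesssim d(G)+\log\log n$ \cite{Lub}. In particular, $\nu\lesssim\log n$.
\end{itemize}

Asymptotic statements refer to a sequence of pairs $(G,k)$ with $n\to\infty$, and \emph{whp} means with probability tending to $1$. We write $a\ll b$ for $a=o(b)$ and $a\lesssim b$ for $a=O(b)$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

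\subsection{Statements of Main Results}

\subsubsection{Spectral Gap and Isoperimetry}

\begin{introdefn}
Give $G$ the uniform measure. Let $R_g$ be the unitary operator $(R_gf)(x)\coloneqq f(xg)$ on $L_2(G)$. For $z\in G^k$, let
\[
\Delta_z\coloneqq I-\frac1{2k}\sum_{i=1}^k\bigl(R_{z_i}+R_{z_i}^{-1}\bigr).
\]
The \emph{spectral gap}, \emph{Cheeger constant} and \emph{log-Sobolev constant} are, respectively,
\[
\gamma(z)\coloneqq\inf_f\frac{\langle\Delta_zf,f\rangle}{\Var(f)},\qquad
\Phi(z)\coloneqq\min_{0<|A|\le n/2}\frac1{2k}\sum_{i=1}^k\frac{|Az_i\triangle A|}{|A|},\qquad
\alpha(z)\coloneqq\inf_f\frac{\langle\Delta_zf,f\rangle}{\Ent(f^2)}.
\]
The infima are over real functions for which the denominator is positive.
\end{introdefn}

A more general form of our first result is Theorem~\ref{thm:Lambda}.

\begin{introthm}\label{thm:A}
Let $X$ be any of $\gamma$, $\Phi$ and $\alpha$. For every $G$ and every $k\ge2\nu$, there is a deterministic $X^*=X^*(G,k)>0$ such that
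\[
\Pp\Bigl(\bigl|\log\bigl(X(Z)/X^*\bigr)\bigr|>\eps\Bigr)\le\frac{C}{\eps^2\log(k/\nu)}
\qquad\text{for all }\eps\in(0,\tfrac12).
\]
In particular, if $k\gg\nu(G)$, then $X(Z)/X^*\to1$ in probability.
\end{introthm}

\begin{intrormk}
No lower bound on the gap is assumed. The theorem covers expanders, and it also covers cyclic groups, where the gap has order $n^{-2/k}$.
\end{intrormk}

\begin{intrormk}\label{rmk:sharp}
The hypothesis cannot be weakened to ``$k\to\infty$ and $G_k$ is connected whp''. Take $G=\Z_2^d$ and $k=d+\lceil\log_2d\rceil+1$, so that $G_k$ is connected whp. Consider the number of characters which are non-trivial on exactly one generator. It is a sum of pairwise independent indicators, with mean $(2^d-1)k2^{-k}\in[\frac14-o(1),\frac12+o(1)]$. So it is zero, and it is positive, each with probability bounded below. On a connected graph, $\gamma\ge4/k$ in the first case and $\gamma=2/k$ in the second.
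\end{intrormk}

\subsubsection{Cutoff}

\begin{introdefn}
Let $p_t$ be the law at time $t$ of the rate-$1$ simple random walk on $G_k^-$ started at $\id$. For $q\in\{2,\infty\}$ and $\eta>0$, the \emph{$L_q$ mixing time} is
\[
t_q(\eta)\coloneqq\inf\{t\ge0:\|np_t-1\|_q\le\eta\}.
\]
\end{introdefn}

A refinement of the next result is Theorem~\ref{thm:product}.

\begin{introthm}\label{thm:B}
Let $G$ be any finite group and let $k\gg\nu(G)$. There is a deterministic $\mathfrak t=\mathfrak t(G,k)$ such that, for every fixed $\eta>0$,
\[
t_\infty(\eta)/\mathfrak t\to1\qquad\text{and}\qquad t_2(\eta)/\mathfrak t\to\tfrac12\qquad\text{in probability.}
\]
Moreover, $\gamma(Z)\,t_\infty(1)\ge c\min\{k/\nu,\log n\}$ whp.
\end{introthm}

\begin{intrormk}
By a theorem of Chen and Saloff-Coste \cite{CSC}, cutoff in $L_q$ for every $q\in(1,\infty)$ follows. Some divergence of $k$ is necessary, since cyclic groups with boundedly many generators have no cutoff \cite{DSC:moderate}.
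\end{intrormk}

\subsubsection{Typical Distance}

\begin{introdefn}
In $G_k^+$ or in $G_k^-$, let $\mcd(\beta)$ be the least radius at which the ball around $\id$ contains at least $\beta n$ vertices. Let $\bard\coloneqq\frac1n\sum_x\dist(\id,x)$ be the mean distance.
\end{introdefn}

A refinement of the next result is Theorem~\ref{thm:dist}.

\begin{introthm}\label{thm:C}
Let $G$ be any finite group. Suppose that $k\gg\nu(G)$ and $\log k\ll\log n$. The following hold in both the directed and the undirected graph.
\begin{itemize}
\item For every $\beta\in(0,1)$, we have $\mcd(\beta)/\bard\to1$ in probability.
\item There is a deterministic $\mathfrak D=\mathfrak D(G,k)$ such that $(1-o(1))\mathfrak D\le\bard\le(2+o(1))\mathfrak D$ whp.
\end{itemize}
\end{introthm}

\begin{intrormk}
In \cite[\S8]{HOT:geom}, two levels of concentration are distinguished: over the vertex, and over the generators. Theorem~\ref{thm:C} establishes the first for all groups, and the second up to a factor $2$. Since $\diam G_k\le2\mcd(\frac23)$, the diameter lies between $(1-o(1))\mathfrak D$ and $(4+o(1))\mathfrak D$ whp.
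\end{intrormk}

\subsubsection{Few Generators}

When $k$ is bounded, the diameter need not concentrate; see \S\ref{sec:hist-dist}. Its order of magnitude is nevertheless deterministic, in every group.

\begin{introthm}\label{thm:D}
Let $G$ be any finite group and let $k\ge7$. Suppose that $k-d(G)$ independent uniform elements generate $G$ whp. Let $X$ be any of $\gamma$, $\Phi$, $\alpha$, $t_\infty(1)$, the mean distance and the diameter; the last two may be directed or undirected. Then there is a deterministic $X^*=X^*(G,k)>0$ such that
\[
\Pp\bigl(e^{-u}\le X(Z)/X^*\le e^u\bigr)\ge1-C/u-o(1)\qquad\text{for all }u>0.
\]
\end{introthm}

\subsection{Historic Overview}

\subsubsection{The Aldous--Diaconis Conjecture}

Aldous and Diaconis \cite{AD} predicted total variation cutoff on $G_k$ for every group, when $k\gg\log n$ and $\log k\ll\log n$. Zhu \cite{Zhu} recently proved this, for all $k\ge2^{14}\log n$ with $\log k\ll\log n$. The proof exploits generators which the walk uses only once, and the expansion given by the Alon--Roichman theorem \cite{AR}. Neither is available in general when $k$ is much smaller than $\log n$.

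Hermon and Olesker-Taylor \cite{HOT:cutoff} proposed extending the conjecture to all diverging $k$, and proved cutoff for Abelian groups when $k-d(G)\gg1$. There are extensions to classes of nilpotent and dihedral groups \cite{HH,HR}, and general criteria for walks on Abelian and nilpotent groups \cite{BHS,HHS}. Theorem~\ref{thm:B} concerns the same question for arbitrary groups, with $L_2$ or $L_\infty$ in place of total variation. On an expander, cutoff in these metrics is automatic. The point of the theorem is that no expansion is needed, and that the time does not depend on the generators.

\subsubsection{Typical Distance and Diameter}\label{sec:hist-dist}

For fixed $k$, Amir and Gurel-Gurevich \cite{AGG} found the order of the diameter for cyclic groups of prime order. Marklof and Str\"ombergsson \cite{MS} and Shapira and Zuck \cite{SZ} obtained non-degenerate limit laws for Abelian groups, and El-Baz and Pagano \cite{EP} did so for nilpotent groups of bounded rank and step. These limit laws show that the constant factors in Theorem~\ref{thm:D} cannot be removed.

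For diverging $k$, the paper \cite{HOT:geom} proves concentration of typical distance at an explicit radius for a wide class of Abelian groups. It also treats nilpotent groups by comparison with their Abelianisations. These arguments depend on the correspondence between words and lattice points.

\subsubsection{Spectral Gap}

Alon and Roichman \cite{AR} showed that $C\log n$ random generators give an expander in any group. With fewer generators, the order of the gap is known for particular families. It is $n^{-2/k}$ for Abelian groups when $k\ge(2+\eps)d(G)$ \cite{HOT:geom}, and it is constant for simple groups of Lie type and bounded rank \cite{BGGT}. Theorem~\ref{thm:A} gives concentration to within a factor $1+o(1)$, without determining the order.

\subsubsection{Nielsen Moves}

Lubotzky and Pak \cite{LP} observed that property (T) for $\Aut(F_k)$ would make the graph of Nielsen moves on generating tuples an expander. Property (T) was proved by Kaluba, Nowak and Ozawa \cite{KNO} for $k=5$, and by Kaluba, Kielak and Nowak \cite{KKN} for $k\ge6$, with computer assistance. The estimate of \cite{KKN} has the correct dependence on $k$, and this is essential here.

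The closest precedent for our approach is due to Fisher \cite{Fisher}. Using the ergodicity of Nielsen moves and the fact that they preserve the existence of a spectral gap, he proved a zero--one law for tuples in $\mathrm{SU}(2)$. Theorem~\ref{thm:D} is a quantitative finite analogue. Theorems~\ref{thm:A}--\ref{thm:C} need two further ideas. We apply property (T) to a small block of generators, which shows that the statistics are stable under noise. We then simulate noise by multiplying many generators by a few others. The first step is in the spirit of the work of Friedgut and Bourgain \cite{Friedgut} on functions of bounded total influence.

\subsection{Additional Remarks}

\subsubsection{Precise Definition of Cayley Graphs}\label{sec:def}

For $z\in G^k$, the directed Cayley graph has an edge from $x$ to $xz_i$ for each $x\in G$ and $i\in[k]$. The undirected graph is obtained by forgetting orientations. Loops and multiple edges are kept. We write $\dist_z(x)$ for the distance from $\id$ to $x$, and $\bard(z)$ for its mean over $x$. Every statement about distances applies to both graphs.

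\subsubsection{Scope of the Results}

We do not prove cutoff in total variation, and we do not remove the factor $2$ in Theorem~\ref{thm:C}; see \S\ref{sec:open}. The deterministic values above are medians or quantiles, and we give no formula for them. Theorem~\ref{thm:KKN} is the only deep result that we quote.

\section{Resampling Generators}\label{sec:resample}

This section shows that the geometry of $G_k$ hardly changes when a small proportion of the generators is resampled. Its main result is Theorem~\ref{thm:resample}. We introduce the statistics to which it applies in \S\ref{sec:regular}, deduce Theorem~\ref{thm:D} in \S\ref{sec:D}, and prepare tools for later sections in \S\ref{sec:shear}.

\subsection{Precise Statement}

\begin{defn}
Let $\Gen\subseteq G^k$ be the set of generating tuples. A \emph{Nielsen move} with \emph{target} $i$ and \emph{helper} $j\ne i$ replaces $z_i$ by one of
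\[
z_iz_j,\qquad z_jz_i,\qquad z_iz_j^{-1},\qquad z_j^{-1}z_i,
\]
and leaves the other entries unchanged. The last two are the \emph{negative} moves; they are the inverses of the first two. The moves preserve $\Gen$, and their orbits in $\Gen$ are the \emph{Nielsen classes}. We write $\sigma$ for a move chosen uniformly among all $4k(k-1)$, independently of everything else.

A function on $G^k$ or on $\Gen$ is \emph{symmetric} if it is invariant under permutations of the entries. A symmetric $F:\Gen\to\R$ is \emph{regular} if
\[
\E|F(\sigma W)-F(W)|\le6/k
\]
whenever $W$ is uniform on a Nielsen class.
\end{defn}

\begin{thm}\label{thm:resample}
Let $\max\{7,2\nu\}\le m\le k$. Let $Z'$ be obtained from $Z$ by resampling $Z_1,\dots,Z_m$ independently. There is an event $\mcg$, determined by $(Z,Z')$ and contained in $\{Z,Z'\in\Gen\}$, with $\Pp(\mcg^c)\le8\cdot2^{-m/\nu}$ and with the following properties.
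\begin{enumerate}
\item[(i)] If $\Psi$ is a symmetric function from $\Gen$ to a Hilbert space, then
\[
\E\bigl[\|\Psi(Z)-\Psi(Z')\|^2;\,\mcg\bigr]\le Cm\,\E\bigl[\|\Psi(\sigma Z)-\Psi(Z)\|^2;\,Z\in\Gen\bigr].
\]
\item[(ii)] If $F$ is regular, then $\E\bigl[|F(Z)-F(Z')|;\,\mcg\bigr]\le Cm/k$.
\end{enumerate}
\end{thm}

\subsection{Outline of Proof}

One cannot compare $Z$ with $Z'$ by deleting the first $m$ generators. In a cyclic group of large order, deleting even one generator changes the diameter by a huge factor.

A Nielsen move is much gentler. It affects only two generators, and an average generator accounts for a fraction $1/k$ of a geodesic or of a Dirichlet form. So a random move changes each of our statistics by a factor $1+O(1/k)$, on average. By property (T), the walk by Nielsen moves on a block of $m$ generators has relaxation time $O(m)$. If $m\gg\nu$, its equilibrium is essentially the uniform law on $G^m$. The Poincar\'e inequality then gives the bound $m/k$.

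\subsection{A Poincar\'e Inequality on Nielsen Classes}

Let $S_m$ be the set of the $4m(m-1)$ left and right transvections of the free group $F_m$ and their inverses. It generates the index-$2$ subgroup $\SAut(F_m)$ of $\Aut(F_m)$. Kaluba, Kielak and Nowak prove that the Laplacian $|S_m|-\sum_{s\in S_m}s$ has spectral gap at least $cm$ in every unitary representation, for all $m\ge7$; see ``Method I'' of \cite{KKN}, its corollary, and its application to $\SAut(F_m)$. After normalisation, this reads as follows.

\begin{thm}[\cite{KKN}]\label{thm:KKN}
There is an absolute constant $C_0$ with the following property. Let $m\ge7$, let $v$ be a vector in a unitary representation of $\SAut(F_m)$, and let $Pv$ be its projection onto the invariant vectors. Then
\[
\|v-Pv\|^2\le C_0\,m\cdot\frac1{|S_m|}\sum_{s\in S_m}\|sv-v\|^2 .
\]
\end{thm}

The group $\SAut(F_m)$ acts on $G^m=\mathrm{Hom}(F_m,G)$, and $S_m$ acts by Nielsen moves. Let $\Omega\subseteq G^m$ be a Nielsen class, let $W,W'$ be independent and uniform on $\Omega$, and let $s$ be a uniform move on $m$ entries. The invariant functions on $\Omega$ are the constants. So every Hilbert-valued $\Psi$ on $\Omega$ satisfies
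\begin{equation}\label{eq:P2}
\E\|\Psi(W)-\Psi(W')\|^2\le2C_0m\,\E\|\Psi(sW)-\Psi(W)\|^2 .
\end{equation}
For real-valued $F$, apply this to $\one\{F\le u\}$ and integrate over $u\in\R$. This gives
\begin{equation}\label{eq:P1}
\E|F(W)-F(W')|\le2C_0m\,\E|F(sW)-F(W)| .
\end{equation}

The next lemma is a standard observation about the product replacement graph; cf.\ \cite{DSC:gen}.

\begin{lem}\label{lem:giant}
Let $d=d(G)$ and $m\ge2d$. All tuples in $G^m$ whose first $m-d$ entries generate $G$ lie in one Nielsen class $\Omega_m$. Moreover, $|\Omega_m|/n^m\ge1-4\cdot2^{-m/\nu}$.
\end{lem}

\begin{proof}
Fix generators $g_1,\dots,g_d$ of $G$. If the first $m-d$ entries generate, then we can use them as helpers to turn the last $d$ entries into $g_1,\dots,g_d$. We can then use these as helpers to turn the first $m-d$ entries into $\id$. This proves the first claim.

The first $m-d$ entries contain $\lfloor(m-d)/\nu\rfloor\ge m/\nu-2$ disjoint blocks of size $\nu$, since $d\le\nu$. Each block generates $G$ with probability at least $\frac12$, independently.
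\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resample}]
Let $\mcg$ be the event that the first $m$ entries of $Z$ and of $Z'$ both form elements of $\Omega_m$. Lemma~\ref{lem:giant} bounds $\Pp(\mcg^c)$. Condition on $Z_{m+1},\dots,Z_k$ and apply \eqref{eq:P2} on $\Omega_m$. We obtain
\[
\E\bigl[\|\Psi(Z)-\Psi(Z')\|^2;\,\mcg\bigr]\le2C_0m\,\E\bigl[\|\Psi(sZ)-\Psi(Z)\|^2;\,Z\in\Gen\bigr],
\]
where $s$ is a uniform move with target and helper in $[m]$. As $\Psi$ is symmetric, the contribution of a given move to the right-hand side depends only on which of the four types it has. Hence we may replace $s$ by $\sigma$, which proves (i).

For (ii), apply (i) to $\one\{F\le u\}$ and integrate over $u$. Then use regularity on each Nielsen class.
\end{proof}

\subsection{Regular Statistics}\label{sec:regular}

\begin{defn}\label{def:bottleneck}
A \emph{length function} is a map $\ell:G\to[0,\infty)$ with $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. A \emph{bottleneck statistic} is a function $\Lambda:\Gen\to(0,\infty)$ of the form
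\[
\Lambda(z)=\inf_{\ell\in\mcl}\frac1k\sum_{i=1}^k\ell(z_i)^2,
\]
where $\mcl$ is a non-empty family of length functions which does not depend on $z$. We set $\Lambda\coloneqq0$ outside $\Gen$.
\end{defn}

We may replace $\mcl$ by its closure in $\R^G$. The infimum is then attained for $z\in\Gen$, since $\max_g\ell(g)\le2n\max_i\ell(z_i)$. Choose a minimiser $\ell_z$ which depends only on the multiset of entries of $z$. Define the \emph{shares}
\begin{equation}\label{eq:shares}
q_i(z)\coloneqq\ell_z(z_i)^2\Big/\sum_{r=1}^k\ell_z(z_r)^2 .
\end{equation}
They sum to $1$, and permuting the entries of $z$ permutes them.

Let $L_2^0$ be the space of functions on $G$ with mean zero. From now on, all traces are taken on $L_2^0$. Put $\Theta_z(t)\coloneqq\tr e^{-t\Delta_z}$. By reversibility and transitivity, the walk on the Cayley graph of $z$ satisfies
\begin{equation}\label{eq:Theta}
\|np_t-1\|_\infty=\Theta_z(t)\qquad\text{and}\qquad\|np_t-1\|_2^2=\Theta_z(2t).
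\end{equation}
Write $T(z)\coloneqq t_\infty(1)$. For $z\in\Gen$, this is the unique $t>0$ with $\Theta_z(t)=1$.

A \emph{state} is a positive semi-definite operator $\rho$ on $L_2^0$ with trace $1$. For a state $\rho$, set
\[
\mathsf e_\rho(g)\coloneqq\tfrac12\bigl\|(R_g-I)\rho^{1/2}\bigr\|_{\mathrm{HS}}^2 .
\]
Since $R_{gh}-I=R_g(R_h-I)+(R_g-I)$, the function $\sqrt{\mathsf e_\rho}$ is a length function. Also,
\begin{equation}\label{eq:energy}
\tr(\rho\Delta_z)=\frac1k\sum_{i=1}^k\mathsf e_\rho(z_i).
\end{equation}

\begin{lem}\label{lem:examples}
Each of $\gamma$, $\Phi$, $\alpha$ and $1/T$ is a bottleneck statistic.
\end{lem}

\begin{proof}
All four are positive on $\Gen$. For $\gamma$ and $\alpha$, use the length functions whose squares are
\[
\|R_gf-f\|_2^2\big/\bigl(2\Var(f)\bigr)\qquad\text{and}\qquad\|R_gf-f\|_2^2\big/\bigl(2\Ent(f^2)\bigr).
\]
For $\Phi$, use $\ell_A(g)^2\coloneqq|Ag\triangle A|/(2|A|)$. This is allowed because the square root of a length function is a length function.

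For $1/T$, let $\mathsf H(\rho)\coloneqq-\tr(\rho\log\rho)$. The Gibbs variational principle says that
\[
\log\Theta_z(t)=\max_\rho\bigl\{\mathsf H(\rho)-t\tr(\rho\Delta_z)\bigr\}.
\]
The maximum is attained at $e^{-t\Delta_z}/\Theta_z(t)$, which has positive entropy because $n\ge3$. Taking $t=T(z)$ gives
\[
1/T(z)=\min_{\rho\,:\,\mathsf H(\rho)>0}\tr(\rho\Delta_z)/\mathsf H(\rho).
\]
By \eqref{eq:energy}, we may use the length functions $\sqrt{\mathsf e_\rho/\mathsf H(\rho)}$.
\end{proof}

\begin{lem}\label{lem:regular}
The following functions of $z$ are regular:
\begin{itemize}
\item $\log\Lambda(z)$, for any bottleneck statistic $\Lambda$;
\item $\log\bard(z)$;
\item $\log(1+\dist_z(x))$, for any fixed $x\in G$.
\end{itemize}
\end{lem}

\begin{proof}
All these functions are symmetric. Let $W$ be uniform on a Nielsen class. Any fixed move $s$ preserves the law of $W$, so $F(sW)-F(W)$ has mean zero. Thus
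\begin{equation}\label{eq:onesided}
\E|F(sW)-F(W)|=2\,\E\bigl(F(sW)-F(W)\bigr)_+ .
\end{equation}

First let $F=\log\Lambda$, and let $s$ have target $i$ and helper $j$. The new entry has squared $\ell_z$-length at most $2\ell_z(z_i)^2+2\ell_z(z_j)^2$. Using $\ell_z$ as a competitor for $\Lambda(sz)$, we get
\[
F(sz)-F(z)\le q_i(z)+2q_j(z).
\]
The right-hand side has average $3/k$ over $(i,j)$. Now apply \eqref{eq:onesided}.

Next consider distances. The left-hand side of \eqref{eq:onesided} is the same for $s$ and $s^{-1}$, so it suffices to average over negative moves. For each $x$, fix a geodesic word for $x$ in the letters of $z$, and let $N_i(x)$ be the number of its letters with index $i$. After a negative move with target $i$, the old entry $z_i$ is a product of two entries of $sz$. So, in either graph,
\[
\dist_{sz}(x)\le\dist_z(x)+N_i(x),\qquad\text{where}\quad\sum_iN_i(x)=\dist_z(x).
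\]
Hence each of the two remaining functions increases by at most a non-negative quantity whose average over $i$ is at most $1/k$. Apply \eqref{eq:onesided} again.
\end{proof}

\subsection{Concentration up to Constants}\label{sec:D}

If a ball $B$ around $\id$ has more than $n/2$ elements, then $BB=G$. By Markov's inequality, this applies to the ball of radius $3\bard(z)$. So, for $z\in\Gen$,
\begin{equation}\label{eq:diam}
\bard(z)\le\max_x\dist_z(x)\le6\bard(z).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By the hypothesis and Lemma~\ref{lem:giant}, $Z\in\Omega_k$ whp. Let $W$ be uniform on $\Omega_k$. For regular $F$, inequality \eqref{eq:P1} with $m=k$ gives $\E|F(W)-\E F(W)|\le12C_0$. Apply Markov's inequality, together with Lemmas~\ref{lem:examples} and~\ref{lem:regular}. The diameter is covered by \eqref{eq:diam}.
\end{proof}

\subsection{Noise Stability and Shears}\label{sec:shear}

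In the rest of the paper, we write
\[
\delta\coloneqq\sqrt{\nu/k},
\]
and we assume that $\delta$ is smaller than a suitable absolute constant. Note that $k\ge\delta^{-2}$. If $m\ge\delta k$, then $m/\nu\ge1/\delta$. So Theorem~\ref{thm:resample} applies to such $m\le k$, with $\Pp(\mcg^c)\le C\delta$.

Every $f:G^k\to\R$ has an orthogonal Hoeffding decomposition $f=\sum_{S\subseteq[k]}f_S$; see \cite[Chapter~8]{OD}. Here $f_S$ depends only on the coordinates in $S$, and has mean zero in each of them separately. Norms of functions on $G^k$ are $L_2$ norms for the uniform measure.

Call $f:G^k\to[0,1]$ a \emph{test function} if it vanishes outside $\Gen$ and equals $\phi\circ F$ on $\Gen$, for some regular $F$ and some $1$-Lipschitz $\phi:\R\to[0,1]$.

\begin{lem}\label{lem:low}
Let $f$ be a test function. For all $I\subseteq[k]$ and $\theta\in(0,1)$,
\[
\sum_{S\cap I\ne\emptyset}\|f_S\|^2\le C\Bigl(\frac{|I|}k+\delta\Bigr)
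\qquad\text{and}\qquad
\sum_{|S|\ge1/\theta}\|f_S\|^2\le C(\theta+\delta).
\]
\end{lem}

\begin{proof}
The first sum increases with $I$ and depends only on $|I|$. So we may replace $I$ by $[m]$, where $m\coloneqq\max\{|I|,\lceil\delta k\rceil\}$. The sum then equals $\frac12\E(f(Z)-f(Z'))^2$. The square is at most $|F(Z)-F(Z')|$ on $\mcg$ and at most $1$ elsewhere. Theorem~\ref{thm:resample}(ii) gives the first bound.

Now average this bound over a random $I$ which contains each index independently with probability $\theta$. A set $S$ with $|S|\ge1/\theta$ meets $I$ with probability at least $1-1/e$. This gives the second bound.
\end{proof}

\begin{defn}
Let $H\subset[k]$ be a set of helpers and let $K\coloneqq[k]\setminus H$. A \emph{labelling} is a map $\kappa:K\to H\cup\{0\}$. The associated \emph{shear} $\tau:G^k\to G^k$ replaces $z_i$ by $z_iz_{\kappa(i)}^{-1}$ for every $i\in K$ with $\kappa(i)\ne0$. A set $S\subseteq K$ is \emph{isolated} if $|S\cap\kappa^{-1}(j)|=1$ for some $j\in H$.
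\end{defn}

A shear is a product of Nielsen moves, so it preserves $\Gen$ and the uniform measure. The next lemma says that it acts on isolated sets like a resampling.

\begin{lem}\label{lem:shear}
Let $f:G^k\to\R$. Let $\bar f\coloneqq\sum_{S\subseteq K}f_S$ be its average over the helpers. Then $\E[\bar f(\tau Z)\mid Z_K]=P_\kappa\bar f$, where $P_\kappa$ is an orthogonal projection on $L_2(G^K)$. This projection commutes with the Hoeffding decomposition, and it annihilates $f_S$ for every isolated $S$.
\end{lem}

\begin{proof}
The group $G^H$ acts on $G^K$: an element $y$ sends $z_i$ to $z_iy_{\kappa(i)}^{-1}$, where $y_0\coloneqq\id$. The conditional expectation is the average over this action. So $P_\kappa$ is the orthogonal projection onto the invariant functions.

Each $y$ acts by a separate bijection on each coordinate, so it commutes with the Hoeffding decomposition. If $S\cap\kappa^{-1}(j)=\{i\}$, then averaging $f_S$ over $y_j$ averages it over its $i$-th coordinate. This gives zero.
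\end{proof}

\section{Spectral Gap and Isoperimetry}

This section proves that every bottleneck statistic concentrates. By Lemma~\ref{lem:examples}, this implies Theorem~\ref{thm:A}.

\subsection{Precise Statement}

\begin{thm}\label{thm:Lambda}
Let $k\ge2\nu$. Let $\Lambda$ be a bottleneck statistic, and let $\Lambda^*$ be a median of $\Lambda(Z)$. Then $\Lambda^*>0$, and
\[
\Pp\Bigl(\bigl|\log\bigl(\Lambda(Z)/\Lambda^*\bigr)\bigr|>\eps\Bigr)\le\frac C{\eps^2\log(k/\nu)}\qquad\text{for all }\eps\in(0,\tfrac12).
\]
\end{thm}

The bound does not depend on the size or complexity of the family $\mcl$.

\subsection{Outline of Proof}

Property (T) alone leaves fluctuations of order $1$ in $\log\Lambda$. These could be caused by a single generator carrying a large share, as in Remark~\ref{rmk:sharp}.

To exclude them, we shear a proportion $\theta$ of the generators by one common helper. For a noise-stable function, this is as effective as resampling those generators. It therefore produces a mean square change of order at least $\theta$ times the variance. On the other hand, the shear changes $\Lambda$ appreciably only if the helper has a share of order at least $1/(\theta k)$. There is only one helper, so this is rare. For a suitable $\theta$, the mean square change is $o(\theta)$, and hence the variance is $o(1)$.

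\subsection{Proof of Concentration}

We have $\Lambda^*>0$ because $\Pp(Z\in\Gen)\ge\frac34$. The bound is trivial when $k/\nu$ is bounded, so we may assume that $\delta$ is small. Define
\[
f\coloneqq\min\bigl\{1,\ \bigl(\tfrac12+\log(\Lambda/\Lambda^*)\bigr)_+\bigr\},
\]
which is $0$ outside $\Gen$. By Lemma~\ref{lem:regular}, $f$ is a test function. It has $\frac12$ as a median, so $\E(f-\frac12)^2\le2\Var(f)$. By Markov's inequality, it suffices to show that
\begin{equation}\label{eq:goal}
\Var(f)\le C/\log(1/\delta).
\end{equation}

Fix $\theta\in[\delta^{1/2},\delta^{1/4}]$; then $\theta k\ge1$. Take $H\coloneqq\{k\}$. Let $J\subseteq[k-1]$ contain each index independently with probability $\theta$, independently of $Z$. Let $\tau$ be the shear which replaces $z_i$ by $z_iz_k^{-1}$ for all $i\in J$. Put
\[
Q(\theta)\coloneqq\E\bigl(f(\tau Z)-f(Z)\bigr)^2 .
\]

\begin{lem}\label{lem:lower}
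We have $\Var(f)\le C\bigl(Q(\theta)/\theta+\delta^{1/4}\bigr)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:low}, $\|f-\bar f\|^2=\sum_{S\ni k}\|f_S\|^2\le C\delta$. For fixed $J$, Lemma~\ref{lem:shear} gives
\[
\|\bar f\circ\tau-\bar f\|^2=2\|\bar f\|^2-2\|P_\kappa\bar f\|^2\ge2\sum_{S\subseteq[k-1]\,:\,|S\cap J|=1}\|f_S\|^2 .
\]
If $S\subseteq[k-1]$ and $1\le|S|\le1/\theta$, then
\[
\Pp(|S\cap J|=1)=|S|\theta(1-\theta)^{|S|-1}\ge\theta/e.
\]
Averaging over $J$ and using the triangle inequality, we obtain
\[
\frac{2\theta}e\sum_{S\subseteq[k-1]\,:\,1\le|S|\le1/\theta}\|f_S\|^2\le3Q(\theta)+6\|f-\bar f\|^2\le3Q(\theta)+C\delta .
\]
Every other non-empty $S$ contains $k$ or has more than $1/\theta$ elements. By Lemma~\ref{lem:low}, these sets contribute at most $C(\theta+\delta)$ to the variance. Finally, $\theta+\delta/\theta\le2\delta^{1/4}$.
\end{proof}

Recall the shares from \eqref{eq:shares}, and set them to $0$ outside $\Gen$. Let $\xi\coloneqq kq_k(Z)$. By symmetry, $\E\xi\le1$. The law of $\xi$ does not depend on $\theta$.

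\begin{lem}\label{lem:upper}
We have $Q(\theta)\le C\bigl(\theta^2+\E\min\{1,\theta\xi\}^2\bigr)$.
\end{lem}

\begin{proof}
Let $z\in\Gen$, and write $q_J\coloneqq\sum_{i\in J}q_i$ and $Y\coloneqq|J|q_k$. We have $\ell_z(z_iz_k^{\pm1})\le\ell_z(z_i)+\ell_z(z_k)$. Using $\ell_z$ as a competitor, and then Cauchy--Schwarz, gives
\[
\frac{\Lambda(\tau^{\pm1}z)}{\Lambda(z)}-1\le\sum_{i\in J}\bigl(2\sqrt{q_iq_k}+q_k\bigr)\le2\sqrt{q_JY}+Y .
\]
The function $f$ is a non-decreasing $1$-Lipschitz function of $\log\Lambda$, with values in $[0,1]$. Hence
\[
\bigl(f(\tau^{\pm1}z)-f(z)\bigr)_+^2\le8q_JY+2\min\{1,Y^2\}.
\]
This also holds outside $\Gen$, where the left-hand side vanishes. Since $\tau$ preserves the uniform measure, the negative part of $f\circ\tau-f$ has the same law as the positive part of $f\circ\tau^{-1}-f$. Therefore
\[
Q(\theta)\le16\,\E[q_JY]+4\,\E\min\{1,Y^2\}.
\]
Now average over $J$, given $Z$. As $\theta k\ge1$, we have
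\[
\E\bigl[q_J|J|\bigm|Z\bigr]\le\theta+\theta^2k\le2\theta^2k
\qquad\text{and}\qquad
\E|J|^2\le2\theta^2k^2 .
\]
The first bound gives $\E[q_JY]\le2\theta^2\,\E\xi\le2\theta^2$. The second bound and Jensen's inequality give $\E\min\{1,Y^2\}\le2\,\E\min\{1,\theta\xi\}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lambda}]
Let $x\ge0$. Summing two geometric series, according to whether $\theta x\le1$ or $\theta x>1$, gives
\[
\sum_{\theta\in\{2^{-r}\,:\,r\ge1\}}\theta^{-1}\min\{1,\theta x\}^2\le4x .
\]
Put $x=\xi$ and take expectations. The interval $[\delta^{1/2},\delta^{1/4}]$ contains at least $c\log(1/\delta)$ powers of $2$. So one of them satisfies
\[
\theta^{-1}\,\E\min\{1,\theta\xi\}^2\le C/\log(1/\delta).
\]
With this choice of $\theta$, Lemmas~\ref{lem:lower} and~\ref{lem:upper} give \eqref{eq:goal}.
\end{proof}

\section{Cutoff}

This section proves Theorem~\ref{thm:B}. The location of the mixing time is already controlled by Theorem~\ref{thm:Lambda}. It remains to show that the relaxation time is of smaller order.

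\subsection{Precise Statement}

Let $\gamma^*$ and $1/T^*$ be medians of the bottleneck statistics $\gamma(Z)$ and $1/T(Z)$.

\begin{thm}\label{thm:product}
If $k/\nu$ exceeds a suitable absolute constant, then $\gamma^*T^*\ge c\min\{k/\nu,\log n\}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:B} given Theorem~\ref{thm:product}]
By Theorem~\ref{thm:Lambda}, $\gamma(Z)/\gamma^*$ and $T(Z)/T^*$ tend to $1$ in probability. This gives the last claim of Theorem~\ref{thm:B}, and shows that $\gamma(Z)T(Z)\to\infty$ in probability.

For $s,t\ge0$, we have $\Theta_z(t+s)\le e^{-\gamma(z)s}\Theta_z(t)$. By \eqref{eq:Theta}, it follows that
\[
|t_\infty(\eta)-T(Z)|\le|\log\eta|/\gamma(Z)\qquad\text{and}\qquad t_2(\eta)=\tfrac12t_\infty(\eta^2).
\]
So we may take $\mathfrak t\coloneqq T^*$.
\end{proof}

\subsection{Outline of Proof}

Suppose that the gap is small and that $\gamma^*T^*\ll k/\nu$. Consider the normalised heat kernel shortly after the mixing time. We show that it moves very little under a Nielsen move. By Theorem~\ref{thm:resample}, it is then almost independent of $Z_1$. But it has low energy, so it is also almost invariant under $Z_1$. Since $Z_1$ is uniform, the kernel is almost invariant under the whole group. This is impossible on $L_2^0$.

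\subsection{Proof of the Product Condition}

Every eigenvalue of $\Delta_z$ is at most $2$, so $T(z)\ge\frac12\log(n-1)$. This proves Theorem~\ref{thm:product} if $\gamma^*>1/50$. Assume from now on that $\gamma^*\le1/50$. Set
\[
L\coloneqq\max\{1,\gamma^*T^*\},\qquad t\coloneqq2eL/\gamma^*,\qquad\rho_z\coloneqq e^{-t\Delta_z}/\Theta_z(t).
\]
Let $\psi(u)\coloneqq(1-|u|)_+$. For $z\in\Gen$, define
\[
w(z)\coloneqq\psi\bigl(\log(\gamma(z)/\gamma^*)\bigr)\,\psi\bigl(\log(T(z)/T^*)\bigr)
\qquad\text{and}\qquad
\Psi(z)\coloneqq w(z)\,\rho_z^{1/2}.
\]
Set both to $0$ outside $\Gen$. Then $\Psi$ is a symmetric function with values in the Hilbert--Schmidt operators on $L_2^0$, and $\|\Psi\|=w\le1$. By Theorem~\ref{thm:Lambda}, $\E w(Z)^2\ge\frac12$ once $k/\nu$ is large enough.

\begin{lem}\label{lem:gibbs}
If $w(z)>0$, then $\tr(\rho_z\Delta_z)\le2e\gamma^*$.
\end{lem}

\begin{proof}
We have $t/2\ge eT^*\ge T(z)$, so $\Theta_z(t/2)\le1$. Also $\Theta_z(t)\ge e^{-\gamma(z)t}$. The function $\log\Theta_z$ is convex, and its derivative at $t$ is $-\tr(\rho_z\Delta_z)$. Hence
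\[
\tfrac t2\tr(\rho_z\Delta_z)\le\log\Theta_z(t/2)-\log\Theta_z(t)\le\gamma(z)t\le e\gamma^*t .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:Psi}
We have $\E\|\Psi(\sigma Z)-\Psi(Z)\|^2\le CL/k$.
\end{lem}

\begin{proof}
Let $z'=\sigma z$. Abbreviate $\rho=\rho_z$ and $\rho'=\rho_{z'}$, and similarly for $w$ and $\Delta$. Since $\rho^{1/2}$ and $\rho'^{1/2}$ are unit vectors,
\begin{equation}\label{eq:split}
\|\Psi(z)-\Psi(z')\|^2\le2|w-w'|+2\cdot\one\{w,w'>0\}\,\|\rho^{1/2}-\rho'^{1/2}\|^2 .
\end{equation}
By Lemma~\ref{lem:regular}, the first term has expectation at most $C/k$.

For the second term, let $(u_a)$ and $(u'_b)$ be orthonormal eigenbases of $\rho$ and $\rho'$, with eigenvalues $r_a$ and $r'_b$. For positive $r,r'$ we have $4(\sqrt r-\sqrt{r'})^2\le(r-r')(\log r-\log r')$. Therefore
\begin{align*}
4\|\rho^{1/2}-\rho'^{1/2}\|^2
&=4\sum_{a,b}|\langle u_a,u'_b\rangle|^2\bigl(\sqrt{r_a}-\sqrt{r'_b}\bigr)^2\\
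&\le\tr\bigl[(\rho-\rho')(\log\rho-\log\rho')\bigr]
=t\tr\bigl[\rho(\Delta'-\Delta)\bigr]+t\tr\bigl[\rho'(\Delta-\Delta')\bigr].
\end{align*}
Suppose that $\sigma$ has target $i$ and helper $j$. Since $\sqrt{\mathsf e_\rho}$ is a length function, \eqref{eq:energy} gives
\[
\tr\bigl[\rho(\Delta'-\Delta)\bigr]\le\tfrac1k\bigl(\mathsf e_\rho(z_i)+2\mathsf e_\rho(z_j)\bigr).
\]
This bound is non-negative. Its average over $\sigma$ is $\frac3k\tr(\rho\Delta)$, which is at most $6e\gamma^*/k$ when $w>0$, by Lemma~\ref{lem:gibbs}. The term involving $\rho'$ is handled in the same way, because $(Z,\sigma Z)$ and $(\sigma Z,Z)$ have the same law. So the second term of \eqref{eq:split} has expectation at most $Ct\gamma^*/k\le CL/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Apply Theorem~\ref{thm:resample}(i) with $m\coloneqq10\nu$, so that $\Pp(\mcg^c)\le1/128$. Together with Lemma~\ref{lem:Psi} and the bound $\|\Psi\|\le1$, it gives
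\begin{equation}\label{eq:close}
\E\|\Psi(Z)-\Psi(Z')\|^2\le CL\nu/k+1/32 .
\end{equation}
By symmetry, \eqref{eq:energy} and Lemma~\ref{lem:gibbs},
\[
\E\|(R_{Z_1}-I)\Psi(Z)\|^2=2\,\E\bigl[w(Z)^2\tr(\rho_Z\Delta_Z)\bigr]\le4e\gamma^*\le\tfrac14 .
\]
On the other hand, $Z_1$ is independent of $Z'$, and $\E R_{Z_1}=0$ on $L_2^0$. So
\[
\E\|(R_{Z_1}-I)\Psi(Z')\|^2=2\,\E w(Z')^2\ge1 .
\]
The operator $R_{Z_1}-I$ has norm at most $2$. By the triangle inequality, the left-hand side of \eqref{eq:close} is thus at least $1/16$. Hence $L\ge ck/\nu$. When $k/\nu$ is large, this forces $L>1$, and so $L=\gamma^*T^*$.
\end{proof}

\section{Typical Distance}

This section proves Theorem~\ref{thm:C}. Concentration over the vertex is shown in \S\ref{sec:vertex}, and the dependence on the generators is bounded in \S\ref{sec:generators}.

\subsection{Precise Statement}

\begin{thm}\label{thm:dist}
Let $U$ be uniform on $G$ and independent of $Z$. If $\delta=\sqrt{\nu/k}$ is smaller than a suitable absolute constant, then the following hold.
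\begin{enumerate}
\item[(i)] $\displaystyle\E\biggl[\Bigl|\frac{\dist_Z(U)}{\bard(Z)}-1\Bigr|;\,Z\in\Gen\biggr]\le C\Bigl(\delta+\frac{\log k}{\log n}\Bigr)$.
\item[(ii)] Let $\eps\coloneqq\delta^{1/16}$. There is a deterministic $\mathfrak D$ with $\Pp\bigl(\mathfrak D\le\bard(Z)\le2e^{2\eps}\mathfrak D\bigr)\ge1-C\eps$.
\end{enumerate}
\end{thm}

Under the hypotheses of Theorem~\ref{thm:C}, $Z\in\Gen$ whp. By (i) and Markov's inequality, whp all but $o(n)$ vertices lie at distance $(1+o(1))\bard(Z)$ from $\id$. So Theorem~\ref{thm:dist} implies Theorem~\ref{thm:C}.

\subsection{Outline of Proof}

The vertices $U$ and $UZ_1$ are adjacent, so they are at almost the same distance from $\id$. Resampling a block which contains $Z_1$ hardly changes either distance. After the resampling, however, $U$ and $UZ_1$ are two independent uniform vertices. This gives (i).

For (ii), we shear all the generators by a small set of helpers. This at most doubles distances. As seen by a noise-stable function, the sheared tuple is almost independent of the original one.

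\subsection{Concentration over the Vertex}\label{sec:vertex}

\begin{proof}[Proof of Theorem~\ref{thm:dist}(i)]
Write $F_x(z)\coloneqq\log(1+\dist_z(x))$. Apply Theorem~\ref{thm:resample} with $m\coloneqq\lceil\delta k\rceil$. By Lemma~\ref{lem:regular},
\[
\E\bigl[|F_x(Z)-F_x(Z')|;\,\mcg\bigr]\le C\delta\qquad\text{for every }x\in G.
\]
Take $U$ independent of $(Z,Z')$, and let $V\coloneqq UZ_1$. Then $V$ is also uniform and independent of $(Z,Z')$. So the same bound holds with $U$ or $V$ in place of $x$.

There is an edge from $U$ to $V$ in the Cayley graph of $Z$. So, on $\mcg$,
\[
F_V(Z)-F_U(Z)\le\frac1{1+\dist_Z(U)} .
\]
The ball of radius $\log n/(2\log(2k+1))$ has at most $\sqrt n$ vertices. So the right-hand side has expectation at most $C\log k/\log n$. Combining these three estimates with $\Pp(\mcg^c)\le C\delta$, we obtain
\begin{equation}\label{eq:UV}
\E\Bigl[\min\bigl\{1,\bigl(F_V(Z')-F_U(Z')\bigr)_+\bigr\};\,Z'\in\Gen\Bigr]\le C\Bigl(\delta+\frac{\log k}{\log n}\Bigr).
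\end{equation}

Since $Z_1$ is independent of $(Z',U)$, the variables $Z'$, $U$ and $V$ are independent and uniform. In particular, $U$ and $V$ may be exchanged. So \eqref{eq:UV} also holds with the absolute value in place of the positive part.

For $a,b>0$, we have $|a-b|\le\max\{a,b\}\min\{1,|\log a-\log b|\}$. By \eqref{eq:diam} and the bound $\bard\ge\frac12$, on $\{Z'\in\Gen\}$ this gives
\[
|\dist_{Z'}(U)-\dist_{Z'}(V)|\le8\,\bard(Z')\min\bigl\{1,|F_U(Z')-F_V(Z')|\bigr\}.
\]
Divide by $\bard(Z')$ and take expectations. The claim follows from Jensen's inequality, applied to the average over $V$.
\end{proof}

\subsection{Dependence on the Generators}\label{sec:generators}

Let $H$ be a set of $h\coloneqq\lceil1/\delta\rceil$ helpers. Choose the labels $\kappa(i)$, for $i\in K$, independently and uniformly from $H$, independently of $Z$. Let $\tau$ be the resulting shear.

\begin{prop}\label{prop:decouple}
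For any test functions $f$ and $g$,
\[
\bigl|\E[f(\tau Z)g(Z)]-\E f(Z)\,\E g(Z)\bigr|\le C\delta^{1/4}.
\]
\end{prop}

\begin{proof}
We have $h/k\le2\delta$. So Lemma~\ref{lem:low} gives $\|f-\bar f\|+\|g-\bar g\|\le C\sqrt\delta$. By Lemma~\ref{lem:shear}, for fixed $\kappa$,
\[
\bigl|\E[\bar f(\tau Z)\bar g(Z)]-\E f\,\E g\bigr|^2\le\|P_\kappa\bar f-\E f\|^2\le\sum_{\substack{\emptyset\ne S\subseteq K\\S\text{ not isolated}}}\|f_S\|^2 .
\]
If a non-empty set $S$ is not isolated, then its least element shares its label with another element of $S$. This has probability at most $|S|/h$. So the sets with $|S|<\delta^{-1/2}$ contribute at most $\sqrt\delta$ to the average of the sum over $\kappa$. By Lemma~\ref{lem:low} with $\theta=\sqrt\delta$, the remaining sets contribute at most $C\sqrt\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}(ii)]
Let $F\coloneqq\log\bard$, with $F\coloneqq+\infty$ outside $\Gen$. Let $a$ be the least real number with $\Pp(F(Z)\le a)\ge\eps$, and put $\mathfrak D\coloneqq e^a$. Then $\Pp(\bard(Z)<\mathfrak D)\le\eps$.

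Define two test functions by setting, on $\Gen$,
\[
g\coloneqq\min\{\eps,(a+\eps-F)_+\}\qquad\text{and}\qquad f\coloneqq\min\{\eps,(F-a-\eps-\log2)_+\}.
\]
Each entry of $z$ is a product of at most two entries of $\tau z$. Hence $F(\tau z)\le F(z)+\log2$, and so $f(\tau z)g(z)=0$ for all $z$. Proposition~\ref{prop:decouple} now gives $\E f\,\E g\le C\delta^{1/4}=C\eps^4$. But
\[
\E g\ge\eps^2\qquad\text{and}\qquad\E f\ge\eps\,\Pp\bigl(a+\log2+2\eps\le F(Z)<\infty\bigr).
\]
So the last probability is at most $C\eps$. Finally, $\Pp(Z\notin\Gen)\le2^{-\lfloor k/\nu\rfloor}\le C\eps$.
\end{proof}

\section{Open Questions and Conjectures}\label{sec:open}

Two natural strengthenings are not reached by our method.

\subsubsection*{1: The Factor 2 in Typical Distance}

\begin{conj}
For any finite groups with $k\gg\nu(G)$, there is a deterministic $\mathfrak D$ such that $\bard(Z)/\mathfrak D\to1$ in probability.
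\end{conj}

The obstacle is a single generator which makes up a positive fraction of a typical geodesic. For a bottleneck statistic, the cost of a Nielsen move is small whenever the helper has a small share, and we were free to use only one helper. For distances, the cost is governed by the target instead. If no generator is used so heavily, in the sense that the squared usage frequencies have sum $o(1)$ in expectation, then the conjecture follows from Theorem~\ref{thm:resample}(i) with $m=k$.

It would also be interesting to know whether $\diam G_k/\bard\to1$ under the assumptions of Theorem~\ref{thm:C}.

\subsubsection*{2: Cutoff in Total Variation}

\begin{conj}
For any finite groups with $k\gg\nu(G)$ and $\log k\ll\log n$, the walk on $G_k$ has total variation cutoff whp.
\end{conj}

This would contain the Aldous--Diaconis conjecture as proved in \cite{Zhu}. Our argument uses the variational formula of Lemma~\ref{lem:examples}, through which a Nielsen move changes the uniform mixing time in a controlled way. We know no substitute for the total variation mixing time.

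\end{document}
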